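# The splitting number can be smaller than the ℵ₀-splitting number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the consistency of $\mathfrak s=\aleph_1<\mathfrak s_\omega=\aleph_2$. The model is obtained by iterating a proper forcing notion with pure decidability and the Laver property. Each step destroys all old $\aleph_0$-splitting families, but the ground model reals remain a splitting family throughout.

## Annotated content

**§0 Introduction**

**§1 Schemes and conditions**

[We define $\mathbb Q$ and show that it adds countably many infinite sets which no old set splits simultaneously.]

**§2 Fusion**

[An extension of one part of a condition can be pasted back into the whole. This gives a fusion construction.]

**§3 Pure decidability and the Laver property**

[The main point is 3.2, which trades extensions with the same trunk for pure extensions.]

**§4 On "$c$ is free over $M$"**

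[We preserve a strong splitting property of a real on a set determined by a nowhere dense tree. Properness follows.]

**§5 The iteration**

[We iterate §4 over countable transitive models and prove the theorem.]

## §0 Introduction

A set $X\subseteq\omega$ *splits* $Z$ if $Z\cap X$ and $Z\setminus X$ are infinite. The splitting number $\mathfrak s$ is the least size of a family such that every infinite $Z\subseteq\omega$ is split by a member. The $\aleph_0$-splitting number $\mathfrak s_\omega$ is the least size of a family such that any countably many infinite sets are split by a single member. Clearly $\mathfrak s\le\mathfrak s_\omega$. Whether equality is provable is an old problem, usually attributed to Malykhin and to Steprāns; see [KW96], [Br98], [Sp04] and [Bl10, §3].

The earlier results point toward equality. We have $\mathfrak s_\omega\le\max\{\mathfrak b,\mathfrak s\}$ and $\min\{\mathrm{cov}(\mathcal M),\mathfrak s_\omega\}\le\mathfrak s$ (see [KW96], [Br98]). The related cardinal $\mathfrak s_{\omega,\omega}$ equals $\mathfrak s$ in ZFC [MRS14]. In particular, a counterexample must satisfy $\mathrm{cov}(\mathcal M)\le\mathfrak s<\mathfrak b$. The Laver model satisfies this, but there $\mathfrak s_\omega=\aleph_1$ by Dow [Do90].

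**0.1 Theorem.** Assume CH. Some proper $\aleph_2$-c.c. forcing notion forces:

(a) every infinite subset of $\omega$ is split by a set from the ground model, so $\mathfrak s=\aleph_1$;

(b) $\mathfrak s_\omega=2^{\aleph_0}=\aleph_2$.

We share with Shelah [Sh707, §§4, 5, 8] the idea of keeping a real in good position over a smaller model during a Laver-type forcing. There, pure decidability gives each name an approximation at every node, and these approximations converge along the successors. The successors are then selected so that the real behaves as prescribed on the approximations. Claims 4.2 and 4.4 resemble that argument.

We use ordinary countable support. In place of fixed ultrafilters we have finitely many "threads", which an extension may subdivide. The finiteness lets us destroy $\aleph_0$-splitting, and the subdivision lets us preserve splitting.

Other ingredients have well-known sources. Our morphisms resemble the substitutions of variable words in [CS84], and the rank arguments are of the kind used in [La76] and [BD85]. Meeting splitting requirements along the branches of a tree is as in [Do90]. The use of non-elementary countable models comes from [JS88] and [Sh630].

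We quote the following facts about countable support iterations of proper forcings; see [Sh98, III, VI] and [BJ95, Ch. 6].

**0.2 Fact.** 1) Such an iteration is proper. Suppose CH holds, the length is $\omega_2$, and each iterand is forced to have size at most the continuum. Then the limit is $\aleph_2$-c.c. and forces $2^{\aleph_0}\le\aleph_2$, and every set of $\aleph_1$ reals lies in an intermediate extension.

2) If all iterands have the Laver property, so does the limit. This property says that for every $f\in\omega^\omega$ in the extension which is bounded by an old function, there is an old sequence $\langle S_n:n<\omega\rangle$ with $|S_n|\le n+1$ and $f(n)\in S_n$ for all $n$.

**0.3 Notation.** Stronger conditions are smaller. Juxtaposition denotes concatenation. We fix a one-to-one list $\langle b_n:n<\omega\rangle$ of $2^{<\omega}$. A tree $R\subseteq2^{<\omega}$ is *nowhere dense* if every member of $2^{<\omega}$ has an extension outside $R$.

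## §1 Schemes and conditions

**1.1 Definition.** 1) Let $A_l$, for $l<\omega$, be nonempty finite sets, called *alphabets*. Their elements are *letters*. A letter is *permanent* if it belongs to all but finitely many $A_l$. A *word* is a member of $W_l=A_0\times\dots\times A_{l-1}$ for some $l\ge1$.

A set $D$ of words is *dense* if every word has an extension in $D$. For $u\in W_l$ put
$$D^u=\{u'w:u'\in W_l,\ uw\in D\}.$$
If $D$ is dense, so is $D^u$.

2) A *scheme* is a triple $S=(\langle A_l:l<\omega\rangle,\mathcal D,\kappa)$ such that:

- $\mathcal D$ is a countable family of dense sets, closed under all the maps $D\mapsto D^u$;
- $\kappa$ is a function from a member of $\mathcal D$ to $\omega$, with $\kappa(u)\ge|u|$.

Every countable family of dense sets generates such a $\mathcal D$.

3) For nonempty $V\subseteq W_l$, the scheme $S|V$ has alphabets $V,A_l,A_{l+1},\dots$. We identify its words with the words of $S$ extending a member of $V$. The function $\kappa$ and the members of $\mathcal D$ are restricted to these words.

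4) A *morphism* $\pi:S'\to S$ is a map from words to words of the form
$$\pi(a_0\dots a_l)=\theta_0(a_0)\,y_0\,\theta_1(a_1)\,y_1\dots\theta_l(a_l)\,y_l,$$
where each $\theta_i$ maps letters to letters and each $y_i$ is a fixed, possibly empty, finite sequence. We require:

(a) $\theta_0$ maps $A'_0$ onto $A_0$;

(b) $\kappa'\subseteq\kappa\circ\pi$;

(c) $\pi^{-1}[D]\in\mathcal D'$ for every $D\in\mathcal D$;

(d) every permanent letter $a$ of $S$ has a *copy*, that is, a permanent letter $a'$ of $S'$ such that $\theta_l(a')=a$ whenever $l\ge1$ and $a'\in A'_l$.

Morphisms compose, and $\pi$ restricts to a morphism $S'|V\to S|\pi[V]$.

A condition describes a process. At each step we may wait, by reading a letter. When $\kappa$ is defined at a distinguished word, we may instead append its value to the trunk. The second kind of step is recorded by a symbol $\star$, which is not a letter.

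**1.2 Definition.** A *condition* $p$ is a hereditarily countable object consisting of a *trunk* $s\in\omega^{<\omega}$, a scheme $S$, a tree $H$ of finite sequences called *histories*, and $\langle V_h,v_h,L_h,s_h:h\in H\rangle$. The *level* of $h$ is $|h|+1$. We require the following, where $h\in H$ has level $l$.

(a) $\emptyset\in H$, $V_\emptyset=W_1$ and $s_\emptyset=s$.

(b) $v_h\in V_h\subseteq W_l$, and $L_h$ is a nonempty finite set of permanent letters.

(c) For each $a\in A_l$ we have $ha\in H$, and
$$V_{ha}=V_h\times\{a\},\quad v_{ha}=v_ha,\quad L_{ha}=L_h,\quad s_{ha}=s_h.$$

(d) The only other possible immediate successor of $h$ is $h\star$. It belongs to $H$ iff $v_h\in\operatorname{dom}\kappa$ and $L_h\subseteq A_l$. In that case
$$V_{h\star}=V_h\times L_h,\qquad s_{h\star}=s_h\langle\kappa(v_h)\rangle.$$

(e) For every $b\in2^{<\omega}$ there are $b'\supseteq b$ and $v\in V_h$ such that
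$$h\subseteq g\in H\ \text{ and }\ b'\subseteq b_{|s_g|}\quad\Longrightarrow\quad v\subseteq v_g.$$

The members of $V_h$ are the *threads* at $h$. A *wait* is a history without stars. The *restriction* $p|h$ has trunk $s_h$, scheme $S|V_h$, and the data of $p$ above $h$. The *successors* of $p$ are the conditions $p|(w\star)$, where $w$ is a wait.

There are conditions: take all $A_l=\{0\}$ and $\kappa(u)=|u|$.

**1.3 Definition.** 1) $q\le_0p$ means that the trunks are equal and some morphism $\pi:S^q\to S^p$ satisfies the following. For $h=h_1\dots h_l\in H^q$ put
$$\bar h=y_0\,\theta_1(h_1)\,y_1\dots\theta_l(h_l)\,y_l,\qquad\text{where }\theta_i(\star)=\star.$$
Then $\bar h\in H^p$ and $\pi(v^q_h)=v^p_{\bar h}$. If $h\star\in H^q$, then also $\theta_{l+1}[L^q_h]=L^p_{\bar h}$.

2) $q\le p$ means that $q\le_0p|h$ for some $h\in H^p$. The forcing $\mathbb Q$ is the set of conditions with this relation, with a formal weakest element added.

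**1.4 Claim.** 1) If $\pi$ witnesses $q\le_0p$, then $s^q_h=s^p_{\bar h}$, $\pi[V^q_h]=V^p_{\bar h}$ and $q|h\le_0p|\bar h$. If $w$ is a wait, then $p|w\le_0p$. Hence $\le$ is a quasi-order, and $q\le_0p$ iff $q\le p$ and the trunks are equal.

2) If $q\le_0p$, every successor of $q$ is $\le_0$ a successor of $p$. Every extension of $p$ with a longer trunk is below a successor of $p$.

3) The successors of $p$ are predense below $p$. So are, for each $l$, the conditions $p|g$ with $g$ of level $l$.

4) Let $\dot e$ name the union of the trunks in the generic filter. Then $p$ forces that for every $n\ge|s^p|$ there is $h\in H^p$ with $|s_h|=n$ and $\dot e(n)=\kappa(v_h)$. In particular, $\dot e$ tends to infinity.

5) Suppose $q$ satisfies 1.2(a)–(d), $p$ is a condition, and $\pi$ is as in 1.3(1). If $\pi$ is one-to-one on $V^q_h$, then $q$ satisfies 1.2(e) at $h$.

*Proof.* The equalities in (1) follow by induction on $h$. The witnessing morphisms are the restriction of $\pi$ and the inclusion of the words of $S|V_w$ into those of $S$. Part (2) follows from (1).

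Since $\operatorname{dom}\kappa$ is dense and $L_h$ consists of permanent letters, every history can be continued by letters and then a star. This gives (3) and (4).

For (5), take $b'$ and $v$ as in 1.2(e) for $\bar h$ in $p$, and use the unique preimage of $v$ in $V^q_h$. $\square_{1.4}$

**1.5 Claim.** For every condition $p$ and morphism $\pi:S'\to S^p$ there is $q\le_0p$ with scheme $S'$, as witnessed by $\pi$. We call it a *lift* of $p$.

*Proof.* Fix a copy $a'$ of each permanent letter $a$. By recursion we define $q$ together with right inverses $\sigma_h:V^p_{\bar h}\to V^q_h$ of $\pi$, starting with any right inverse $\sigma_\emptyset$. Put
$$v^q_h=\sigma_h(v^p_{\bar h}),\qquad L^q_h=\{a':a\in L^p_{\bar h}\}.$$
If $h$ has level $l$ and $a\in A'_l$, let $\sigma_{ha}(v\,\theta_l(a)\,y_l)=\sigma_h(v)a$.

If 1.2(d) puts $h\star$ in $H^q$, then $\bar h\star\in H^p$ by 1.1(4)(b),(d). In that case let $\sigma_{h\star}(v\,a\,y_l)=\sigma_h(v)a'$ for $a\in L^p_{\bar h}$.

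If $b',v$ witness 1.2(e) at $\bar h$, then $b',\sigma_h(v)$ witness it at $h$. $\square_{1.5}$

As a special case, we may restrict $\kappa$ to a dense subset of its domain, enlarge $\mathcal D$ accordingly, and lift along the identity. We call this *thinning*. Recall that if a dense set is divided into finitely many parts, every word has an extension above which one part is dense.

**1.6 Claim.** For $b\in2^{<\omega}$ let $\dot B_b=\{\dot e(n):b\subseteq b_n\}$. Then $\mathbb Q$ forces that these sets are infinite and that no ground model set splits all of them.

*Proof.* They are infinite by 1.4(4). Let $p$ and $X\subseteq\omega$ be given. Colour $u\in\operatorname{dom}\kappa$ by the truth value of "$\kappa(u)\in X$". Treating the letters of $A_0$ in turn, find a wait $w$ such that for each $a\in A_0$ some colour $\varepsilon_a$ is dense above $aw$. Thin $p|w$ to $q$ by keeping only colour $\varepsilon_a$ above $aw$.

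By 1.2(e) at the empty history of $q$, there is $b$ such that all $v^q_g$ with $b\subseteq b_{|s_g|}$ extend the same thread. By 1.4(4), $q$ forces $\dot B_b\subseteq^*X$ or $\dot B_b\subseteq^*\omega\setminus X$. $\square_{1.6}$

## §2 Fusion

We identify conditions which differ by a renaming of $A_0$ or by a renaming of $\bigcup_{l\ge1}A_l$.

**2.1 Definition.** 1) For $l\ge1$, $q\le_lp$ means that $q\le_0p$ by a morphism such that:

(a) $A^q_i=A^p_i$ and $\theta_i$ is the identity for $i<l$, and $y_i$ is empty for $i<l-1$;

(b) each permanent letter of $p$ is its own copy;

(c) $\kappa^q$ and $\kappa^p$ have the same restriction to words of length $<l$, and $L^q_h=L^p_h$ for histories of level $<l$.

In this case $p$ and $q$ have the same histories of level $\le l$.

2) We call $q$ a *pure* extension of $p$ if $q\le_1p$. It is *tight* if also $L^q_\emptyset=L^p_\emptyset$.

Up to renaming, "pure" just means that $\theta_0$ is a bijection. Thinnings, and restrictions to waits, are tight extensions.

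**2.2 Claim.** Let $\emptyset\ne V\subseteq W^p_l$. Let $\pi:T\to S^p|V$ be a morphism in which $\theta_0$ is the identity and the permanent letters of $p$ are their own copies.

1) There is $q\le_lp$, by a morphism extending $\pi$, such that $S^q|V$ is $T$, except that its family $\mathcal D$ may be larger. Moreover, $q|g$ is a tight extension of $p|g$ for every $g$ of level $l$.

2) Suppose $V=V_g$ and $\pi$ witnesses $r\le_1p|g$. Suppose also that $r$ is tight, or $g$ is empty, or $g$ ends with a star. Then in (1) we can instead have $q|g\le_0r$ for this particular $g$.

*Proof.* 1) Use the alphabets $A_0^p,\dots,A^p_{l-1},A^T_1,A^T_2,\dots$. Define $\pi'$ to be the identity on words of length $<l$, and put
$$\pi'(u\,a_1\dots a_k)=u\,y_0\,\theta_1(a_1)\,y_1\dots\theta_k(a_k)\,y_k\qquad(u\in W^p_l).$$

$(*)$ For $D\in\mathcal D^p$, the set $\pi'^{-1}[D]$ is dense.

[Why? Fix $v\in V$. For $u\in W^p_l$ we have $\pi'(uw)\in D$ iff $\pi(vw)\in D^u$. Now $D^u\in\mathcal D^p$, so 1.1(4)(c) applies.]

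Let $\kappa'$ be $\kappa^T$ on words extending a member of $V$, and $\kappa^p\circ\pi'$ on the set $O$ of all other words. Its domain is dense by $(*)$. Let $\mathcal D'$ be generated by this domain, the sets in $(*)$, and the sets $E\cup O$ for $E\in\mathcal D^T$.

Keep the data of $p$ below level $l$. Above each $g$ of level $l$ use the lift of $p|g$, with permanent letters as their own copies. Clause 1.2(e) holds by 1.5 from level $l$ on, and by 1.4(5) below it.

2) Above $g$, use the data of $r$. The hypothesis guarantees that 1.2(c) is respected at the predecessor of $g$. $\square_{2.2}$

We refer to (2) as *replacing* $p|g$ by $r$.

Here is another instance of 2.2(1). Take

- $y\in A_l\times\dots\times A_{m-1}$, where $m\ge l$;
- a nonempty finite set $A$ and a map $\theta:A\to A_m$ fixing the permanent letters which lie in $A$;
- $K\subseteq\{u\in W_l:uy\in\operatorname{dom}\kappa\}$.

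Let $T$ have alphabets $W_l,A,A_{m+1},\dots$, and put $\pi(u)=uy$ and $\pi(uaw)=uy\,\theta(a)\,w$. Pull back $\kappa$ and $\mathcal D$, but among the words of $W_l$ keep only those in $K$ in the domain of $\kappa$. Enlarge $\mathcal D$ as needed. We say that the resulting $q\le_lp$ is obtained by *closing level $l$* with $y,A,\theta,K$.

**2.3 Construction.** A *fusion* is a sequence $p_1,p_2,\dots$ with $p_{l+1}\le_lp_l$, built as follows. We fix the witnessing morphisms and use their compositions.

At the start of stage $l$, a bookkeeping supplies a nonempty finite set $A^l$ of permanent letters of $p_l$, a word $u^l\in W_l$, and a *request*. The request is either "point" or a set $D\in\mathcal D^{p_k}$ for some $k\le l$.

We pass to any $p'\le_lp_l$ we wish. Then we close level $l$ to obtain $p_{l+1}$, using $A\supseteq A^l$ and:

- for the request $D$, a sequence $y$ such that $u^ly$ is mapped into $D$, and $K=\emptyset$;
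- for the request "point", a sequence $y$ with $u^ly\in\operatorname{dom}\kappa^{p'}$, and $K=\{u^l\}$.

There are arbitrarily long such $y$, and every sufficiently long one can be used. Unless stated otherwise, $A=A^l$.

Only countably many objects ever appear. So we can arrange that every permanent letter of every $p_k$ lies in almost all $A^l$. We can also arrange that, for every word already fixed and every request, some stage has that request and has $u^l$ extending that word.

**2.4 Claim.** Every fusion has a limit $q$, with $q\le_lp_l$ for all $l$.

*Proof.* Take from $p_{l+1}$ the alphabet $A_l$, the values of $\kappa$ on words of length $l$, and the data for histories of level $l$. These do not change later.

The image in $p_k$ of a given word also stabilizes. This defines a map $\pi_k$ of the form 1.1(4). By the bookkeeping, $\operatorname{dom}\kappa^q$ and all $\pi_k^{-1}[D]$, for $D\in\mathcal D^{p_k}$, are dense. Let them generate $\mathcal D^q$. Every permanent letter of $p_k$ is permanent in $q$ and is its own copy. So $\pi_k$ is a morphism.

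Each instance of 1.2(a)–(d) and of 1.3(1) is inherited from a sufficiently late $p_l$. Clause 1.2(e) follows from 1.4(5). $\square_{2.4}$

A set of conditions is *$0$-open* if it is closed under $\le_0$-extensions. It is *purely dense* if every condition has a pure extension in it.

**2.5 Conclusion.** 1) If $\mathcal E$ is $0$-open and purely dense, every $p$ has a tight extension $q$ such that $q|h\in\mathcal E$ whenever $h$ contains a star.

2) If the successors of $p$ are coloured with finitely many colours, there are a colour and a tight extension $q$ of $p$ such that every successor of $q$ is $\le_0$ a successor of $p$ of that colour.

*Proof.* 1) At stage $l$ of a fusion, replace the restriction to each history of level $l$ ending in a star by a pure extension in $\mathcal E$.

2) Give the word $v_\emptyset w$ the colour of $p|(w\star)$. Some colour is dense above some $v_\emptyset w_0$. Thin $p|w_0$, keeping only this colour above $v_\emptyset w_0$. $\square_{2.5}$

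## §3 Pure decidability and the Laver property

**3.1 Definition.** A set $\mathcal G$ of conditions is *inductive* if it contains every condition all of whose successors are in $\mathcal G$. A condition *rejects* $\mathcal G$ if it has no $\le_0$-extension in $\mathcal G$.

**3.2 Claim.** If $\mathcal G$ is open and inductive, every $p$ has a pure extension which belongs to $\mathcal G$ or rejects $\mathcal G$.

*Proof.* Define the *size* of $r$ as $|A^r_0|\cdot|L^r_\emptyset|$. Restriction to a wait does not change the size.

*Case 1: For every $k$, every tight extension of $p$ has a tight extension with no $\le_0$-extension in $\mathcal G$ of size $\le k$.*

Run a fusion from $p$. At stage $l$, use tight replacements to give the restriction to each wait of level $l$ this property for $k=l$. Let $q$ be the limit.

Suppose $r\le_0q$, $r\in\mathcal G$, and $r$ has size $k$. Take a wait $w$ of $r$ of level $\ge k$. Then $r|w\in\mathcal G$ has size $k$ and $r|w\le_0q|\bar w$, a contradiction. So $q$ rejects $\mathcal G$.

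*Case 2: Not Case 1.*

After passing to a tight extension, we have $k$ such that:

$\boxtimes$ Every tight extension of $p$ has a $\le_0$-extension in $\mathcal G$ of size $\le k$.

Fix a set $L^*$ of $k$ new letters. We run a fusion from $p$ which keeps $L_\emptyset$ unchanged. The letters of $L^*$ are put into $A_l$ at stage $l$, and are not used in the later alphabets of $p_{l+1}$. Thus they become permanent only in the limit.

Call stage $l$ *special* if the request is "point" and $u^l=v_g$ for a wait $g$. At any other stage, close level $l$ with $A=A^l\cup L^*$, choosing $\theta$ arbitrarily on $L^*$.

At a special stage, $\boxtimes$ gives $r=r_g\in\mathcal G$ of size $\le k$ with $r\le_0p_l|g$, say by $\pi^r$. By restricting to a wait and renaming, we may assume that:

- $\langle\star\rangle$ is a history of $r$;
- the permanent letters of $p_l$ are their own copies, and $A^l\subseteq A^r_1$;
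- no letter of $r$ is in $L^*$.

Choose a right inverse $\sigma:V_g\to A^r_0$ of $\theta^r_0$ with $\sigma(v_g)=v^r_\emptyset$. For $a\in L^*$ choose a right inverse $\sigma_a$ of $\theta_0^r$ and a letter $i_a\in L^r_\emptyset$ so that
$$(v,a)\mapsto(\sigma_a(v),i_a)\quad\text{maps }V_g\times L^*\text{ onto }A^r_0\times L^r_\emptyset.$$
This is possible because the target has at most $k$ elements, and each element of $A_0^r$ is in the range of some right inverse.

Let $T$ have alphabets $V_g,\ A^r_1\cup L^*,\ A^r_2,\ A^r_3,\dots$. Map its words to words of $r$ by
$$\psi(v)=\sigma(v),\qquad
\psi(vaw)=\begin{cases}\sigma(v)\,a\,w&a\in A^r_1,\\ \sigma_a(v)\,i_a\,w&a\in L^*.\end{cases}$$
Put $\kappa^T=\kappa^r\circ\psi$, and let $\mathcal D^T$ be generated by the preimages of the members of $\mathcal D^r$. These preimages are dense.

Now $\pi^r\circ\psi:T\to S^{p_l}|V_g$ satisfies the hypothesis of 2.2. Apply 2.2(1). Then close level $l$ with $y$ empty, $A=A^r_1\cup L^*$, $\theta$ the identity and $K=\{v_g\}$. Note that $\psi$ restricts to a morphism from $T|(V_g\times L^*)$ to the scheme of $r|\langle\star\rangle$.

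Let $S$ be the scheme of the limit. For a wait $g$, we have $v_g\in\operatorname{dom}\kappa^S$ exactly when $g$ was treated at a special stage. For each such $g$, compose the limit morphism to $p_{l+1}$ with $\psi$. This gives a morphism from $S|(V_g\times L^*)$ to the scheme of $r_g|\langle\star\rangle$. Let $q_g$ be a lift of $r_g|\langle\star\rangle$ along it.

Define $q$ on the scheme $S$, with the trunk of $p$, by
$$v^q_\emptyset=v^p_\emptyset,\qquad L^q_\emptyset=L^*,\qquad q|(g\star)=q_g.$$
The limit morphism $S\to S^p$ satisfies 1.3(1) for $q$. Indeed, at a special $g$ it maps $L^*$ onto $L^p_\emptyset$ through $L^{r_g}_\emptyset$, and above $g\star$ it factors through the morphism witnessing $r_g\le_0p_l|g$. Clause 1.2(e) holds at waits by 1.4(5), and elsewhere by 1.5.

So $q$ is a pure extension of $p$. Each successor $q_g$ is below $r_g$, hence in $\mathcal G$. Therefore $q\in\mathcal G$. $\square_{3.2}$

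**3.3 Claim.** If $\mathcal G$ is open and inductive, every $p$ has a pure extension which belongs to $\mathcal G$ or has no extension in $\mathcal G$.

*Proof.* First, a condition $r$ which rejects $\mathcal G$ has a tight extension all of whose successors reject $\mathcal G$.

[Why? By 3.2 and 2.5(1), we may assume each successor belongs to $\mathcal G$ or rejects it. By 2.5(2), we may assume the same alternative holds for all successors. The first alternative would put a $\le_0$-extension of $r$ in $\mathcal G$.]

Let $\mathcal E$ consist of the members of $\mathcal G$ and the conditions which, along with all their successors, reject $\mathcal G$. Then $\mathcal E$ is $0$-open and purely dense. By 2.5(1), $p$ has a pure extension $q$ all of whose restrictions are in $\mathcal E$.

If $q\notin\mathcal G$, induction on the number of stars in $h$ shows that every $q|h$ rejects $\mathcal G$. Then no extension of $q$ is in $\mathcal G$. $\square_{3.3}$

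**3.4 Conclusion.** 1) For an open dense $I\subseteq\mathbb Q$, the least inductive set $\mathrm{cl}(I)\supseteq I$ is open and purely dense.

2) If $\tau$ names a member of a finite set, every condition has a tight extension deciding $\tau$.

*Proof.* 1) Openness follows from 1.4(2), by induction on the stage at which a condition enters $\mathrm{cl}(I)$. Now apply 3.3.

2) The conditions forcing a given statement form an open inductive set. By 3.3, the conditions deciding $\tau$ are therefore purely dense. Apply 2.5(1), and then 2.5(2) with the decided values as colours. $\square_{3.4}$

**3.5 Claim.** $\mathbb Q$ has the Laver property.

*Proof.* Let $p$ force that $\dot f$ is bounded by a given old function. Run a fusion from $p$. Let $N_l$ be the number of histories of level $l$, and put $n_0=0$.

At stage $l$ choose $n_l>n_{l-1}$ with $n_l\ge N_l(|A^l|+1)$. Then $N_{l+1}\le n_l$, whatever else is done at this stage. By 3.4(2) and tight replacements, make the restriction to every history of level $l$ decide $\dot f{\restriction}n_l$.

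Suppose $n_{l-1}\le n<n_l$. By 1.4(3), the limit allows at most $N_l$ values for $\dot f(n)$, and $N_l\le n+1$. $\square_{3.5}$

## §4 On "$c$ is free over $M$"

**4.1 Definition.** Let $\dot x$ name a subset of $\omega$ of size at most some fixed $j<\omega$.

1) A condition $r$ *settles* $\dot x$ with *core* $x_0$ if $r\Vdash x_0\subseteq\dot x$ and, for every $m$, all sufficiently long waits $w$ satisfy
$$r|w\Vdash\dot x\cap m\subseteq x_0.$$

2) We say $r$ is *prepared* for $\dot x$ if it decides $|\dot x|$ and all its restrictions settle $\dot x$.

The core equals $\{z:r\Vdash z\in\dot x\}$. A $\le_0$-extension of $r$ settles $\dot x$ with the same core. Every extension of a prepared condition is prepared.

**4.2 Claim.** The conditions prepared for $\dot x$ are purely dense.

*Proof.* Given a condition, choose a pure extension $r$ and a set $x_0$ of maximal size with $r\Vdash x_0\subseteq\dot x$. Run a fusion from $r$, using 3.4(2) to make the restriction to every wait of level $l$ decide $\dot x\cap l$. These restrictions are pure extensions of $r$, so by maximality the decided set is contained in $x_0$.

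Thus the conditions settling $\dot x$ are purely dense. Now use 3.4(2) and 2.5(1). $\square_{4.2}$

**4.3 Definition.** 1) A *candidate* is a countable transitive model of enough of ZFC for the arguments above. We use only collapses of countable elementary submodels of a large $H(\chi)$, and their generic extensions.

2) A sequence $\langle x_m:m<\omega\rangle$ is *sparse in* $\Omega\subseteq\omega$ if $x_m\subseteq\Omega\setminus m$ and the sizes $|x_m|$ have a finite bound. Empty sets are allowed.

3) Let $M$ be a candidate and $\Omega\in M$. A real $c\in2^\omega$ is *free on $\Omega$ over $M$* if for every such sequence in $M$ and every $\varepsilon<2$ there is $m$ such that $c$ is constantly $\varepsilon$ on $x_m$.

4) For unbounded $e\in\omega^\omega$ let $o_e(z)=\min\{n:e(n)>z\}$. For a tree $R\subseteq2^{<\omega}$ let
$$Y(e,R)=\{z:b_n\in R\text{ for all }n\in\{o_e(z)-1,\ o_e(z)\}\cap\omega\}.$$

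A Cohen real over $M$ is free on $\omega$ over $M$. If $c$ is free on $\Omega$ over $M$, then $c^{-1}\{1\}$ splits every infinite subset of $\Omega$ in $M$.

For a candidate $M$ we have $\mathbb Q^M\subseteq\mathbb Q$. The order and compatibility are $\Sigma^1_1$ in codes for conditions, so both are absolute between $M$ and the universe. Restrictions and successors are also computed correctly in $M$.

**4.4 Main Claim.** Assume:

(a) $M$ is a candidate and $p\in\mathbb Q^M$;

(b) $R\in M$ is a nowhere dense tree;

(c) $c$ is free on $\Omega$ over $M$.

Then some $q\le_0p$ forces:

($\alpha$) $G^M=G\cap\mathbb Q^M$ is generic over $M$;

($\beta$) $c$ is free on $\Omega\cap Y(\dot e,R)$ over $M[G^M]$.

*Proof.* Let $\langle I_k:k<\omega\rangle$ list the open dense subsets of $\mathbb Q^M$ in $M$. List also all pairs
$$(\langle\dot x^n_m:m<\omega\rangle,\ \varepsilon_n)\qquad(n<\omega),$$
where $\varepsilon_n<2$ and the sequence of names belongs to $M$ and is forced to be sparse in $\Omega\cap Y(\dot e,R)$, with a fixed bound on the sizes. Call the $n$-th pair *task $n$*. Every such sparse sequence in a generic extension of $M$ is named in this list. Cores, preparedness and $\mathrm{cl}(I_k)$ are computed in $M$.

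We run a fusion from $p$ in which every $p_l$ and every witnessing morphism belongs to $M$. The whole sequence need not belong to $M$. There are now two point requests, "point of colour $0$" and "point of colour $1$". The bookkeeping makes both requests above every word.

To each history $h$ we attach a task $n(h)$ and one name $\dot x_h$ from that task. The restriction of the current condition to $h$ will be prepared for $\dot x_h$. Its core is denoted by $x_h$, and it is unaffected by later stages. The task is *done* at $h$ if $|x_h|$ is the decided value of $|\dot x_h|$.

*Step A: the histories of level $l$.*

A history ending in a letter inherits the task and name of its predecessor. So does $h\star$, unless the task is done at $h$. In that case $h\star$ starts task $n(h)+1$. The empty history starts task $0$.

Suppose $g$ starts task $n$. Working in $M$, use 4.2 to choose for each $m$ a pure extension $r_m$ of the restriction to $g$ which is prepared for $\dot x^n_m$. Their cores form a sparse sequence in $\Omega$. Choose $m$ such that $c$ is constantly $\varepsilon_n$ on the core of $r_m$. Replace the restriction to $g$ by $r_m$, and put $\dot x_g=\dot x^n_m$.

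Next, for each $g$ of level $l$ ending in a star, replace the restriction to $g$ by a pure extension in $\bigcap_{k\le l}\mathrm{cl}(I_k)$. Let $p'\le_lp_l$ be the result.

*Step B: closing level $l$.*

Only the request "point of colour $\varepsilon$" needs care. Let $F$ be the finite set of histories $h$ of level $l$ with $v_h=u^l$. For long enough $y$ with $u^ly\in\operatorname{dom}\kappa^{p'}$, each $hy\star$ with $h\in F$ is a history of $p'$. Put
$$\mathrm{new}_h(y)=\big(\text{the core of }p'|(hy\star)\text{ for }\dot x_h\big)\setminus x_h.$$
These are subsets of $\Omega$ of bounded size. Since $p'|h$ settles $\dot x_h$, they avoid any given finite set once $y$ is long enough.

$(*)_1$ If $b_{|s_h|}\notin R$, then $\mathrm{new}_h(y)=\emptyset$ for all long enough $y$.

[Why? Let $i=|s_h|$, and suppose $z\in\mathrm{new}_h(y)$ exceeds all entries of $s_h$. Some successor of $p'|(hy\star)$ forces $\dot e(i+1)>z$. It then forces $o_{\dot e}(z)\in\{i,i+1\}$. It also forces $z\in Y(\dot e,R)$, so $b_i\in R$.]

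In $M$, choose usable sequences $y^m$, for $m<\omega$, so long that $(*)_1$ applies and
$$\Big\langle\bigcup_{h\in F}\mathrm{new}_h(y^m):m<\omega\Big\rangle$$
is sparse in $\Omega$. By freeness, $c$ is constantly $\varepsilon$ on one of these unions. Close level $l$ using the corresponding $y^m$, and give $u^l$ colour $\varepsilon$.

*Step C: subdividing the threads.*

Let $q^0$ be the limit. Every word in $\operatorname{dom}\kappa^{q^0}$ has a colour, and both colours are dense. For a history $h$ put
$$\varepsilon(h)=\begin{cases}\varepsilon_{n(h)}&b_{|s_h|}\in R,\\0&\text{otherwise.}\end{cases}$$
This value does not change when a letter is appended to $h$.

The first alphabet of $q$ is $A_0\times2$, and its other alphabets are those of $q^0$. Let $\pi$ forget the new coordinate. Define
$$\kappa^q((a,\varepsilon)w)=\kappa^{q^0}(aw)\quad\text{exactly when }aw\text{ has colour }\varepsilon.$$
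Let $\mathcal D^q$ be generated by this domain and the preimages of the members of $\mathcal D^{q^0}$. By recursion on histories, put $L^q_h=L^{q^0}_h$ and let $v^q_h$ be the preimage of $v^{q^0}_h$ with new coordinate $\varepsilon(h)$. Every history of $q$ is a history of $q^0$.

To check 1.2(e), first extend the given $b$ outside $R$, and then apply 1.2(e) in $q^0$. All the relevant histories $g$ have $\varepsilon(g)=0$, so their words $v_g^q$ extend one thread. Hence $q$ is a condition, and $q\le_0q^0\le_0p$.

$(*)_2$ For every history $h$ of $q$, the real $c$ is constantly $\varepsilon_{n(h)}$ on $x_h$.

[Why? When a task starts, this holds by Step A. Appending a letter does not change the core. Suppose $h\star\in H^q$ inherits its task. Then $x_{h\star}=x_h\cup\mathrm{new}_h(y)$, for the $y$ chosen in Step B. If $b_{|s_h|}\notin R$, nothing is added, by $(*)_1$. Otherwise $v^{q^0}_h$ has colour $\varepsilon_{n(h)}$, and Step B applies.]

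*Step D: genericity.*

If $r\in\mathrm{cl}(I_k)$, then $I_k$ is predense below $r$ in the full forcing $\mathbb Q$. This follows from 1.4(3), by induction on the stage at which $r$ enters $\mathrm{cl}(I_k)$ in $M$.

Every extension of $q$ has an extension below some $q|g$, where $g$ has level $\ge k$ and ends in a star. By Step A, $I_k$ is therefore predense below $q$. Since the order and compatibility are absolute, ($\alpha$) follows.

*Step E: every task gets done.*

We show by induction on $n$ that every $q'\le q$ has an extension below some $q|h$ at which task $n$ is done.

Using the induction hypothesis and one more star if $n>0$, we may assume $q'\le q|h$ with $n(h)=n$. By ($\alpha$), we may also assume $q'\le r$, where $r\in\mathbb Q^M$ decides $\dot x_h$ to be $x$. Take $h'\supseteq h$ with $q'\le_0q|h'$.

Suppose task $n$ is not done at any history from $h$ to $h'$. Then $\dot x_{h'}=\dot x_h$. Moreover $q'\le_0t$ for some $t\in\mathbb Q^M$ which settles this name with core $x_{h'}$ and forces $|\dot x_h|>|x_{h'}|$. Take $m$ with $x\subseteq m$. For a long wait $w$ of $q'$, the condition $q'|w$ is below a restriction of $t$ which forces $\dot x_h\cap m\subseteq x_{h'}$. This restriction is incompatible with $r$ in $M$, contradicting absoluteness.

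So $q$ forces that every task is done. With $(*)_2$, this gives ($\beta$). $\square_{4.4}$

**4.5 Conclusion.** $\mathbb Q$ is proper.

*Proof.* Let $N\prec H(\chi)$ be countable. Its transitive collapse fixes the conditions in $N$, since they are hereditarily countable. Apply 4.4 to the collapse, with $\Omega=\emptyset$. $\square_{4.5}$

## §5 The iteration

Let $\langle\mathbb P_\alpha:\alpha\le\omega_2\rangle$ be the countable support iteration of $\mathbb Q$, with $\mathbb Q$ reinterpreted at each stage. For a generic $G$, write $G(\alpha)$ for the filter at stage $\alpha$.

We use two elementary facts about such iterations. A condition $p$ is in $G$ iff $p(\alpha)[G_\alpha]\in G(\alpha)$ for all $\alpha$. For limit $\beta$ and $p\in\mathbb P_\beta$, densely many $r$ either force $p$ into the generic filter or have $r{\restriction}\alpha$ incompatible with $p{\restriction}\alpha$ for some $\alpha<\beta$.

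**5.1 Context.** Fix:

(a) a candidate $M$, an ordinal $\gamma\in M$, and the iteration $\langle\bar{\mathbb P}_\alpha:\alpha\le\gamma\rangle$ of $\mathbb Q$ as computed in $M$;

(b) an increasing map $j:\gamma\to\omega_2$;

(c) a sequence $\langle R_\xi:\xi<\gamma\rangle\in M$ of nowhere dense trees;

(d) a Cohen real $c$ over $M$, taken from the ground model.

Put $\hat\alpha=\sup\{j(\xi)+1:\xi<\alpha\}$. In the extension by $\mathbb P_{\hat\alpha}$, define recursively
$$K_\alpha=\{p\in\bar{\mathbb P}_\alpha:\text{for all }\xi<\alpha,\ K_\xi\text{ is generic over }M\text{ and }p(\xi)[K_\xi]\in G(j(\xi))\}.$$
Let $\dot e_\xi$ name the generic real at stage $\xi$. Let $\dot\Omega_\alpha\in M$ be the $\bar{\mathbb P}_\alpha$-name for $\bigcap_{\xi<\alpha}Y(\dot e_\xi,R_\xi)$, with $\Omega_0=\omega$.

Call $q\in\mathbb P_{\hat\alpha}$ *$\alpha$-good* if it forces that $K_\alpha$ is generic over $M$ and that $c$ is free on $\Omega_\alpha$ over $M[K_\alpha]$. The empty condition is $0$-good.

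**5.2 Claim.** Let $\alpha\le\beta\le\gamma$. Suppose $q$ is $\alpha$-good and forces $\dot p\in\bar{\mathbb P}_\beta$ and $\dot p{\restriction}\alpha\in K_\alpha$. Then some $\beta$-good $q'$ with $q'{\restriction}\hat\alpha=q$ forces $\dot p\in K_\beta$.

*Proof.* We use induction on $\beta$, and may assume $\alpha<\beta$.

*Case 1: $\beta=\xi+1$.*

By induction we may assume $\alpha=\xi$. Extend $q$ trivially up to $j(\xi)$. In the extension by $\mathbb P_{j(\xi)}$, apply 4.4 to $M[K_\xi]$, $p(\xi)[K_\xi]$, $R_\xi$ and $\Omega_\xi$. Let $q'(j(\xi))$ name the resulting condition.

*Case 2: $\beta$ is a limit.*

Choose $\alpha=\alpha_0<\alpha_1<\dots$ cofinal in $\beta$. List the open dense sets $I_n\in M$ of $\bar{\mathbb P}_\beta$. As in 4.4, list all tasks $(\langle\dot x^n_m:m<\omega\rangle,\varepsilon_n)$, now for sequences sparse in $\dot\Omega_\beta$.

We construct $\alpha_n$-good conditions $q_n$ and names $\dot p_n$ for decreasing members of $\bar{\mathbb P}_\beta$, such that $q_n\Vdash\dot p_n{\restriction}\alpha_n\in K_{\alpha_n}$. Start with $q_0=q$ and $\dot p_0=\dot p$.

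Work in an extension containing $q_n$. Inside $M[K_{\alpha_n}]$, choose for each $m$ a condition $r_m\le p_n$ in $I_n$ such that $r_m{\restriction}\alpha_n\in K_{\alpha_n}$ and $r_m$ decides $\dot x^n_m$ to be some $x_m$. Then $r_m{\restriction}\alpha_n$ forces $x_m\subseteq\dot\Omega_{\alpha_n}$. So $\langle x_m:m<\omega\rangle$ is sparse in $\Omega_{\alpha_n}$.

By freeness, choose $m$ such that $c$ is constantly $\varepsilon_n$ on $x_m$, and let $p_{n+1}=r_m$. The induction hypothesis, applied to $\dot p_{n+1}{\restriction}\alpha_{n+1}$, gives $q_{n+1}$ with $q_{n+1}{\restriction}\hat\alpha_n=q_n$.

Let $q'=\bigcup_nq_n$. It forces every $p_n$ into $K_\beta$. The set $K_\beta$ is upward closed and meets every $I_n$. If $p\in K_\beta$, all proper initial segments of $p$ and $p_n$ are compatible, so some $p_n$ forces in $M$ that $p$ is in the generic filter. Hence the members of $K_\beta$ are pairwise compatible, and $K_\beta$ is generic over $M$. Freeness follows from the choice of the $p_n$. $\square_{5.2}$

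**5.3 Claim.** Let $\omega\le\delta<\omega_1$, and let $p\in\mathbb P_\delta$ force that $\dot Z\subseteq\omega$ is infinite. There are $q\le p$ and nowhere dense trees $\langle R_\xi:\xi<\delta\rangle$ in the ground model such that
$$q\Vdash\dot Z\cap\bigcap_{\xi<\delta}Y(\dot e_\xi,R_\xi)\text{ is infinite}.$$

*Proof.* List $\delta\times2$ as $\langle(\xi_r,i_r):r<\omega\rangle$, and work in the extension. For $z\in Z$, let $t_r(z)\in2^\omega$ be $b_n$ followed by zeros, where $n=\max\{o_{e_{\xi_r}}(z)-i_r,0\}$.

By compactness, choose $z_0<z_1<\dots$ in $Z$ such that, for each $n$, the tuple $\langle t_r(z_k){\restriction}n:r<n\rangle$ is the same for all $k\ge n$. Let $f(n)$ be the set of these tuples as $k$ ranges over $\omega$. Then $|f(n)|\le n+1$, and $f(n)$ ranges over a finite set depending only on $n$.

By 3.5, 4.5 and 0.2(2), $\mathbb P_\delta$ has the Laver property. So there is a ground model sequence $\langle U_n:n<\omega\rangle$ of sets of tuples with $f(n)\subseteq U_n$ and $|U_n|\le(n+1)^2$. Put
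$$C_r=\{t\in2^\omega:\text{for all }n>r,\ t{\restriction}n\text{ is the }r\text{-th entry of a member of }U_n\}.$$
This set is closed. It is nowhere dense, because it has at most $(n+1)^2$ initial segments of length $n>r$. It contains every $t_r(z_k)$.

Let $R_\xi$ consist of the initial segments of members of the two sets $C_r$ with $\xi_r=\xi$. Then every $z_k$ belongs to every $Y(e_\xi,R_\xi)$. Take $q\le p$ deciding such a sequence $\langle U_n:n<\omega\rangle$. $\square_{5.3}$

Claim 5.3 handles only countably many stages. We therefore use 5.2 twice: first to move a name to an iteration of countable length, and then to move back.

**5.4 Claim.** $\mathbb P_{\omega_2}$ forces that every infinite subset of $\omega$ is split by a ground model set.

*Proof.* Let $p$ force that $\dot Z\subseteq\omega$ is infinite. Take a countable $N\prec H(\chi)$ containing $p$ and $\dot Z$. Let $M_0$ be its transitive collapse, and denote images under the collapse by bars. Let $\delta$ be the order type of $N\cap\omega_2$, and let $j:\delta\to N\cap\omega_2$ be the increasing enumeration.

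Apply 5.2 to $M_0$, using the identity map on $\delta$ and empty trees. We obtain $q_0\in\mathbb P_\delta$ forcing that the set defined in 5.1, which we now call $K^0$, is generic over $M_0$ and contains $\bar p$. Let $\dot Z_0$ be the $\mathbb P_\delta$-name for the value of the collapsed name of $\dot Z$ under $K^0$. By 5.3, after strengthening $q_0$, there are nowhere dense trees $R_\xi$ such that

$(*)_1$ $q_0$ forces that $\dot Z_0\cap\bigcap_{\xi<\delta}Y(\dot e_\xi,R_\xi)$ is infinite.

Let $M$ be the collapse of a countable elementary submodel containing $M_0,\bar p,q_0,\dot Z_0$, the collapsed name of $\dot Z$, and $\langle R_\xi:\xi<\delta\rangle$. This second collapse fixes $M_0$, its elements, and the sequence of trees. Choose a Cohen real $c$ over $M$.

Apply 5.2 to $M$, the map $j$, these trees and $c$. We obtain a $\delta$-good $q\in\mathbb P_{\omega_2}$ forcing the image of $q_0$ into $K=K_\delta$.

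Let $G\ni q$ be generic. In $M[K]$, compute $K^0$ and $Z_0$ from $K$. By elementarity, $K^0$ is generic over $M_0$ and contains $\bar p$. By $(*)_1$, $Z_0\cap\Omega_\delta$ is infinite. By freeness,

$(*)_2$ $c^{-1}\{1\}$ splits $Z_0$.

It remains to show that $p\in G$ and $Z_0=\dot Z[G]$. By the definitions in 5.1, the filters at the individual stages satisfy
$$K^0(\xi)\subseteq K(\xi)\subseteq G(j(\xi)).$$
Put $j(\delta)=\omega_2$. We prove by induction on $\xi\le\delta$:

$(*)_3$ If $r\in N\cap\mathbb P_{j(\xi)}$ and $\bar r\in K^0_\xi$, then $r\in G_{j(\xi)}$.

For $\zeta<\xi$, the induction hypothesis shows that $G_{j(\zeta)}$ is generic over $N$. It also shows that the collapse extends to an isomorphism from $N[G_{j(\zeta)}]$ onto $M_0[K^0_\zeta]$. This isomorphism fixes hereditarily countable sets. Therefore
$$r(j(\zeta))[G_{j(\zeta)}]=\bar r(\zeta)[K^0_\zeta]\in G(j(\zeta)).$$
The support of $r$ is contained in $N\cap j(\xi)$, so $(*)_3$ follows.

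Taking $\xi=\delta$ gives $p\in G$ and $\dot Z[G]=Z_0$. Thus $q$ is compatible with $p$, and it forces that the ground model set $c^{-1}\{1\}$ splits $\dot Z$. $\square_{5.4}$

**5.5 Proof of Theorem 0.1.** The forcing $\mathbb Q$ is proper and has size at most the continuum. By CH and 0.2(1), $\mathbb P_{\omega_2}$ is proper and $\aleph_2$-c.c., and it forces $2^{\aleph_0}\le\aleph_2$. Clause (a) follows from 5.4 and CH.

Any family of at most $\aleph_1$ subsets of $\omega$ lies in the extension by some $\mathbb P_\alpha$ with $\alpha<\omega_2$. By 1.6, stage $\alpha$ adds countably many infinite sets which no member of the family splits simultaneously. Hence $\mathfrak s_\omega=2^{\aleph_0}=\aleph_2$. $\square_{0.1}$

**5.6 Discussion.** 1) By the inequalities quoted in §0, the model satisfies
$$\mathrm{cov}(\mathcal M)=\mathfrak s=\mathfrak s_{\omega,\omega}=\aleph_1<\mathfrak s_\omega=\mathfrak b=\aleph_2.$$

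2) The proof uses countable support, so it gives only this pair of values. It does not decide whether $\aleph_1<\mathfrak s<\mathfrak s_\omega$ is consistent.

## Glossary

- 1.1: scheme, permanent letter, morphism, copy.
- 1.2–1.5: condition, history, thread, wait, successor, $\le_0$, lift, thinning.
- 2.1–2.4: $\le_l$, pure, tight, replacing, closing a level, fusion, $0$-open, purely dense.
- 3.1–3.4: inductive, rejects, $\mathrm{cl}(I)$.
- 4.1–4.3: settles, core, prepared, candidate, sparse, free, $Y(e,R)$.
- 5.1: $K_\alpha$, $\Omega_\alpha$, $\alpha$-good.

## References

[BJ95] T. Bartoszyński and H. Judah, *Set Theory: On the Structure of the Real Line*, A K Peters, 1995.

[BD85] J. Baumgartner and P. Dordal, Adjoining dominating functions, *J. Symbolic Logic* 50 (1985).

[Bl10] A. Blass, Combinatorial cardinal characteristics of the continuum, in *Handbook of Set Theory*, Springer, 2010.

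[Br98] J. Brendle, Around splitting and reaping, *Comment. Math. Univ. Carolin.* 39 (1998), 269–279.

[CS84] T. Carlson and S. Simpson, A dual form of Ramsey's theorem, *Adv. Math.* 53 (1984).

[Do90] A. Dow, Two classes of Fréchet–Urysohn spaces, *Proc. Amer. Math. Soc.* 108 (1990).

[JS88] H. Judah and S. Shelah, Souslin forcing, *J. Symbolic Logic* 53 (1988).

[KW96] A. Kamburelis and B. Węglorz, Splittings, *Arch. Math. Logic* 35 (1996).

[La76] R. Laver, On the consistency of Borel's conjecture, *Acta Math.* 137 (1976).

[MRS14] H. Mildenberger, D. Raghavan and J. Steprāns, Splitting families and complete separability, *Canad. Math. Bull.* 57 (2014).

[Sh98] S. Shelah, *Proper and Improper Forcing*, 2nd ed., Springer, 1998.

[Sh630] S. Shelah, Properness without elementaricity, *J. Appl. Anal.* 10 (2004).

[Sh707] S. Shelah, Long iterations for the continuum, arXiv preprint, 2001.

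[Sp04] O. Spinas, Analytic countably splitting families, *J. Symbolic Logic* 69 (2004).
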